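\documentclass[11pt]{amsart}

\usepackage{amsmath}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{claim}[theorem]{Claim}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\cf}{cf}
\DeclareMathOperator{\pcf}{pcf}
\DeclareMathOperator{\otp}{otp}

\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\rk}[1]{\lVert #1\rVert}

\title{The Galvin--Hajnal Rank and the Power of $\aleph_\omega$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show in ZFC that if $\aleph_\omega$ is a strong limit, then
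$2^{\aleph_\omega}\leq\aleph_{\rk{\varphi}}$ for some function
$\varphi\colon\omega_1\to\omega_1$, where $\rk{\varphi}$ is the Galvin--Hajnal
rank. This extends the rank bound of Galvin and Hajnal to countable cofinality.
It follows that Chang's Conjecture, or a saturated ideal on $\omega_1$, lowers
Shelah's bound on $2^{\aleph_\omega}$ from $\aleph_{\omega_4}$ to
$\aleph_{\omega_2}$. The main step is to prove that whenever
$2^{\aleph_1}<\aleph_{\omega_1}$, there are $\aleph_{\omega_1}^{\aleph_1}$ many
uncountable subsets of $\aleph_{\omega_1}$ with pairwise countable intersections.
\end{abstract}

\maketitle

\section{Introduction}

Our subject is the power of a strong limit cardinal of countable cofinality and
the way it is controlled by the combinatorics of $\omega_1$. Let us first fix
some terminology. Suppose that $\kappa$ is regular and uncountable. For
$\psi,\varphi\colon\kappa\to\kappa$, write $\psi<^*\varphi$ if
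$\psi(i)<\varphi(i)$ for all sufficiently large $i<\kappa$. This relation is well
founded, and the \emph{Galvin--Hajnal rank} is defined by
\[ \rk{\varphi}=\sup\{\rk{\psi}+1\mid\psi<^*\varphi\}. \]
A family of functions on an unbounded subset of $\kappa$ is \emph{eventually
different} if any two of its members agree only on a bounded set. \emph{Chang's
Conjecture} is the statement
$(\aleph_2,\aleph_1)\twoheadrightarrow(\aleph_1,\aleph_0)$, which says that every
structure on $\omega_2$ in a countable language has an elementary substructure of
size $\aleph_1$ whose intersection with $\omega_1$ is countable.

Shortly after Silver's theorem \cite{Silver}, Galvin and Hajnal \cite{GH} proved
that if $\aleph_{\omega_1}$ is a strong limit, then the index of
$2^{\aleph_{\omega_1}}$ is bounded in terms of the ranks of functions from
$\omega_1$ to $\omega_1$. Hypotheses about $\omega_1$ can therefore limit
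$2^{\aleph_{\omega_1}}$. Magidor \cite{MagidorCC} showed that Chang's Conjecture
gives $2^{\aleph_{\omega_1}}<\aleph_{\omega_2}$ in this situation, and Jech and
Prikry \cite{JP} drew the same conclusion from an $\aleph_2$-saturated ideal on
$\omega_1$. These arguments use the uncountability of the cofinality in an
essential way.

The picture at $\aleph_\omega$ is different. Relative to large cardinals, the
generalized continuum hypothesis can first fail there \cite{MagidorSCH}, and
$2^{\aleph_\omega}$ can be $\aleph_{\alpha+1}$ for any given countably infinite
$\alpha$ while $\aleph_\omega$ is a strong limit \cite{ShelahInd}. The two
classical upper bounds are due to Shelah: if $\aleph_\omega$ is a strong limit,
then $2^{\aleph_\omega}<\aleph_{(2^{\aleph_0})^+}$ \cite[Chapter XIII]{ShelahPF}
and $2^{\aleph_\omega}<\aleph_{\omega_4}$ \cite{ShelahCA}. A recent account of
both is given by Golshani \cite{Golshani}. The second bound comes from a few
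abstract properties of the pcf operation, and the constructions of Jech and
Shelah \cite{JS} and of Er-rhaimini and Veli\v{c}kovi\'c \cite{EV} show that these
properties by themselves cannot bring it down to $\aleph_{\omega_2}$. Under
additional assumptions, Garti \cite{Garti} obtained bounds of the form
$2^{\aleph_\delta}<\aleph_{|\delta|^{+3}}$. As far as we know, it has remained
open whether the theorems of Magidor and of Jech and Prikry hold with
$\aleph_\omega$ in place of $\aleph_{\omega_1}$.

We show that they do, because the rank bound itself holds at countable
cofinality. This is a theorem of ZFC.

\begin{theorem}\label{thm:rank}
Let $\kappa$ be a regular uncountable cardinal and let $\sigma$ be an infinite
cardinal with $\sigma^\kappa=\sigma$. There is $\varphi\colon\kappa\to\kappa$ such
that
\[ (\sigma^{+\kappa})^\kappa\leq\sigma^{+\rk{\varphi}}. \]
In particular,
\begin{enumerate}
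\item if $2^{\aleph_1}<\aleph_{\omega_1}$, then
$\aleph_{\omega_1}^{\aleph_1}\leq\aleph_{\rk{\varphi}}$ for some
$\varphi\colon\omega_1\to\omega_1$, and
\item if $\aleph_\omega$ is a strong limit, then
$2^{\aleph_\omega}\leq\aleph_{\rk{\varphi}}$ for some
$\varphi\colon\omega_1\to\omega_1$.
\end{enumerate}
\end{theorem}

The argument of Galvin and Hajnal gives this under the extra hypothesis that
$\nu^\kappa<\sigma^{+\kappa}$ for every $\nu<\sigma^{+\kappa}$. For
$\kappa=\omega_1$, that hypothesis excludes the case
$\aleph_\omega^{\aleph_0}>\aleph_{\omega_1}$, which is the one that we want to
understand. Removing it has the following consequence.

\begin{theorem}\label{thm:chang}
Suppose that $\aleph_\omega$ is a strong limit. If Chang's Conjecture holds, or if
$\omega_1$ carries an $\aleph_2$-saturated ideal, then
$2^{\aleph_\omega}<\aleph_{\omega_2}$.
\end{theorem}

The weak Chang conjecture (Definition \ref{def:wcc}) already suffices, and Theorem
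\ref{thm:general} gives a version for every singular strong limit which is not a
fixed point of the $\aleph$-function. Since Chang's Conjecture is preserved by ccc
forcing, the hypothesis of Theorem \ref{thm:chang} allows $2^{\aleph_0}$ to be
arbitrarily large below $\aleph_\omega$.

Both theorems rest on a result about almost disjoint families. Following Kojman
\cite{Kojman}, we call a subset of $[\mu]^\kappa$ \emph{dense} if every member of
$[\mu]^\kappa$ includes one of its members, and we let $\cD(\mu,\kappa)$ be the
least size of a dense set.

\begin{theorem}\label{thm:density}
Let $\kappa$ and $\sigma$ be as in Theorem \ref{thm:rank} and let
$\mu=\sigma^{+\kappa}$. Then $\cD(\mu,\kappa)=\mu^\kappa$. Moreover, for some
$\varphi\colon\kappa\to\kappa$, the product $\prod_{i<\kappa}\sigma^{+\varphi(i)}$
contains an eventually different family of size $\mu^\kappa$.
\end{theorem}

When $\mu^{<\kappa}=\mu$, such a family is obtained by coding initial segments.
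When $\mu^{<\kappa}>\mu$ this coding is not available, and our replacement for it
is Proposition \ref{prop:main}. Its proof borrows two ideas of Shelah. One is the
recursive choice of functions which escape the suprema over a prescribed family of
sets, which he uses to build scales in \cite[Chapter II]{ShelahCA}. The other is a
$\Delta$-system lemma for ordinal functions from \cite[Section 6]{ShelahFurther}.
The new point is to place such functions in the rows of a matrix with $\kappa$
rows, where fewer than $\kappa$ cofinalities are available, so that two rows have
to share one.

Our results do not lower the bound $\aleph_{\omega_4}$ in ZFC alone, since ZFC does
not prove that the ranks are small. They also leave open whether a strong limit
$\aleph_\omega$ can have power above $\aleph_{\omega_1}$. By Theorem
\ref{thm:density}, a positive answer to the next question would give the bound
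$\aleph_{\omega_2}$ outright, both at $\aleph_\omega$ and at $\aleph_{\omega_1}$.

\begin{question}
Does $2^{\aleph_1}<\aleph_{\omega_1}$ imply that
$\cD(\aleph_{\omega_1},\aleph_1)<\aleph_{\omega_2}$?
\end{question}

Shelah's bound has a form which needs no assumption on cardinal arithmetic, while
our proof uses that $2^{\aleph_1}$ is small.

\begin{question}
Does Chang's Conjecture alone imply that
$\cf([\aleph_\omega]^{\aleph_0},\subseteq)<\aleph_{\omega_2}$?
\end{question}

Here is the plan of the paper. Section \ref{products} collects three lemmas on
products of ordinals. Section \ref{main} contains the main argument, and Section
\ref{adfamilies} derives Theorem \ref{thm:density} from it. In Section \ref{ranks}
we pass to ranks and obtain Theorem \ref{thm:rank}. Theorem \ref{thm:chang} and
its version for other singular cardinals are proved in Section \ref{chang}.

\section{Products of ordinals}\label{products}

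From now until the end of Section \ref{ranks}, $\kappa$ is regular and uncountable
and $\sigma$ is an infinite cardinal with $\sigma^\kappa=\sigma$. In particular
$2^\kappa\leq\sigma$. We set $\mu=\sigma^{+\kappa}$ and $\mu_i=\sigma^{+(i+1)}$ for
$i<\kappa$. Limit ordinals are nonzero. For a limit ordinal $\delta\leq\kappa$, let
\[ \fa_\delta=\{\mu_i\mid i<\delta\}. \]
This is the set of all regular cardinals between $\sigma$ and the singular cardinal
$\sigma^{+\delta}$.

Products of ordinals are always ordered pointwise, and their cofinality refers to
this order. The empty product has cofinality $1$. The only result of pcf theory
that we need is the following theorem of Shelah \cite{ShelahCA}; see also
\cite[Sections 4 and 5]{AM}.

\begin{theorem}[Shelah]\label{thm:shelah}
Suppose that $\nu>\sigma$ is singular and that the set $\fa$ of regular cardinals
in the interval $(\sigma,\nu)$ has size at most $\sigma$. Then
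\[ \cf([\nu]^\sigma,\subseteq)=\max\pcf(\fa)=\cf\Bigl(\prod\fa\Bigr). \]
In particular, this cardinal is regular.
\end{theorem}

\begin{lemma}\label{lem:power}
For every limit $\delta\leq\kappa$, the cardinal $(\sigma^{+\delta})^\kappa$ is
regular and equal to $\cf(\prod\fa_\delta)$.
\end{lemma}

\begin{proof}
Let $\nu=\sigma^{+\delta}$. By Theorem \ref{thm:shelah},
\[ \nu^\kappa\leq\cf([\nu]^\sigma,\subseteq)\cdot\sigma^\kappa
=\cf\Bigl(\prod\fa_\delta\Bigr)\leq\nu^{|\delta|}\leq\nu^\kappa. \qedhere \]
\end{proof}

The next lemma says that the cofinality of a product depends only on which
cofinalities occur among its factors, and not on how often they occur.

\begin{lemma}\label{lem:repeat}
Let $g$ be a function from a set $R$ of size at most $\kappa$ to the ordinals of
cofinality greater than $\kappa$, and let $\fb=\{\cf(g(p))\mid p\in R\}$. Then
$\cf(\prod_{p\in R}g(p))=\cf(\prod\fb)$.
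\end{lemma}

\begin{proof}
For each $p\in R$, fix an increasing cofinal map $d_p\colon\cf(g(p))\to g(p)$. Send
$v\in\prod\fb$ to the function $p\mapsto d_p(v(\cf(g(p))))$. This is an order
embedding of $\prod\fb$ into $\prod_{p\in R}g(p)$. Its range is cofinal, because
every member of $\fb$ is regular and greater than $|R|$.
\end{proof}

The last lemma is a form of Shelah's $\Delta$-system lemma
\cite[Section 6]{ShelahFurther}. We include the short proof.

\begin{lemma}\label{lem:delta}
Let $X$ be a set of size at most $\kappa$, and let
$\la F_\beta\mid\beta<\mu^+\ra$ be a sequence of functions from $X$ to the
ordinals. There are an unbounded $Z\subseteq\mu^+$, a set $P\subseteq X$ and a
function $g$ from $X$ to the ordinals such that
\begin{enumerate}
\item for all $\beta\in Z$, we have $F_\beta(p)<g(p)$ if $p\in P$ and
$F_\beta(p)=g(p)$ if $p\in X\setminus P$,
\item $\cf(g(p))>\sigma$ for all $p\in P$, and
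\item for every $u\in\prod_{p\in P}g(p)$, there is $\beta\in Z$ with
$u(p)<F_\beta(p)$ for all $p\in P$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\chi$ be a large regular cardinal. Using $\sigma^\kappa=\sigma$, choose
$M\prec H(\chi)$ of size $\sigma$ which is closed under $\kappa$-sequences,
contains the given sequence, and includes $X\cup(\sigma+1)$. Let
$\beta^*=\sup(M\cap\mu^+)<\mu^+$.

For $p\in X$, let $g(p)$ be the least ordinal in $M$ which is at least
$F_{\beta^*}(p)$. There is one, since $\sup_{\beta<\mu^+}F_\beta(p)\in M$. Let
$P=\{p\in X\mid F_{\beta^*}(p)<g(p)\}$, and let $Z$ be the set of all
$\beta<\mu^+$ which satisfy the requirement in (1). By the closure of $M$, both $g$
and $P$ are in $M$, and hence so is $Z$. Since $\beta^*\in Z$, no member of
$M\cap\mu^+$ is a strict upper bound for $Z$. So $Z$ is unbounded.

For $p\in P$, the minimality of $g(p)$ gives
\[ M\cap g(p)\subseteq F_{\beta^*}(p)<g(p). \]
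If $\cf(g(p))\leq\sigma$, then $M$ includes a cofinal subset of $g(p)$, which
contradicts this. So (2) holds. Finally, if $u\in M\cap\prod_{p\in P}g(p)$, then
$u(p)\in M\cap g(p)$ for all $p\in P$, so $\beta^*$ witnesses (3) for $u$. Thus
there is no counterexample to (3) in $M$, and by elementarity there is none at all.
\end{proof}

\section{A bound for short products}\label{main}

This section is devoted to the following proposition, which bounds the powers of
the cardinals below $\mu$ by the size of a family of subsets of $\mu^+$.

\begin{proposition}\label{prop:main}
Let $\delta<\kappa$ be a limit ordinal and let $\cT\subseteq[\mu^+]^{\leq\kappa}$.
Suppose that for every sequence $\la\beta_j\mid j<\kappa\ra$ of ordinals below
$\mu^+$, there is $y\in\cT$ such that
\[ |\{j<\kappa\mid\beta_j\in y\}|>|\delta|. \]
Then $(\sigma^{+\delta})^\kappa\leq|\cT|$.
\end{proposition}

We will use a standard diagonal construction.

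\begin{lemma}\label{lem:chain}
There is a sequence $\la s_\beta\mid\beta<\mu^+\ra$ in $\prod_{i<\kappa}\mu_i$ such
that whenever $\alpha<\beta$, we have $s_\alpha(i)<s_\beta(i)$ for all sufficiently
large $i<\kappa$.
\end{lemma}

\begin{proof}
At stage $\beta$, write $\beta$ as the union of a $\subseteq$-increasing sequence
$\la b_i\mid i<\kappa\ra$ with $|b_i|<\mu_i$, and let
$s_\beta(i)=\sup\{s_\alpha(i)+1\mid\alpha\in b_i\}$.
\end{proof}

Fix such a sequence, let $\delta$ and $\cT$ be as in the proposition, and write
$\fa=\fa_\delta$. Suppose that the conclusion fails. By Lemma \ref{lem:power}, this
means that
\[ |\cT|<\cf\Bigl(\prod\fa\Bigr). \]
For $y\in\cT$, let $\bar y=\{s_\beta(i)\mid\beta\in y,\ i<\kappa\}$. This is a
subset of $\mu$ of size at most $\kappa$.

\begin{claim}\label{claim:codes}
There is a sequence $\la f_\xi\mid\xi<\mu\ra$ in $\prod\fa$ with the following
property. For all $\xi<\mu$ and $y\in\cT$, there is $a\in\fa$ such that
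$f_\eta(a)<f_\xi(a)$ for every $\eta\in\bar y\cap\xi$.
\end{claim}

\begin{proof}
Suppose that $f_\eta$ has been chosen for all $\eta<\xi$. For $y\in\cT$, let $h_y$
be the pointwise supremum of $\{f_\eta\mid\eta\in\bar y\cap\xi\}$. Then
$h_y\in\prod\fa$, since $\kappa<\min(\fa)$. The set $\{h_y\mid y\in\cT\}$ is too
small to be cofinal, so we can choose $f_\xi\in\prod\fa$ such that
$f_\xi\not\leq h_y$ for every $y\in\cT$.
\end{proof}

For $\beta<\mu^+$, define a function $F_\beta$ on $\kappa\times\fa$ by
\[ F_\beta(i,a)=f_{s_\beta(i)}(a). \]
We think of $F_\beta$ as a matrix whose $i$-th row is $f_{s_\beta(i)}$. There are
$\mu^+$ many indices $\beta$, but there are at most $\mu_i$ possibilities for the
$i$-th row.

Apply Lemma \ref{lem:delta} to this sequence to obtain $Z$, $P$ and $g$. For
$p\in P$, let $\pi(p)=\cf(g(p))$. If $p=(i,a)\in P$, then $F_\beta(p)<a$ for all
$\beta$, so clause (3) of the lemma gives $g(p)\leq a$. By clause (2), $\pi(p)$ is
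then a regular cardinal in the interval $(\sigma,a]$. Hence
\[ \pi\colon P\to\fa. \]
For each $j<\kappa$, we collect the cofinalities which occur in row $j$, and then
all the places in the matrix where one of them occurs:
\begin{align*}
\fb_j&=\{\pi(j,a)\mid(j,a)\in P\},\\
R_j&=\{p\in P\mid\pi(p)\in\fb_j\}.
\end{align*}

\begin{claim}\label{claim:witness}
For every $j<\kappa$, there is $Z_j\subseteq Z$ of size at most $\mu_j$ such that
for each $\beta\in Z$, some $\alpha\in Z_j$ satisfies $F_\beta(p)\leq F_\alpha(p)$
for all $p\in R_j$.
\end{claim}

\begin{proof}
By clauses (1) and (3) of Lemma \ref{lem:delta}, for every $R\subseteq P$ the set
$\{F_\beta\restriction R\mid\beta\in Z\}$ is a cofinal subset of
$\prod_{p\in R}g(p)$. Let $P_j=P\cap(\{j\}\times\fa)$. The restriction
$F_\beta\restriction P_j$ is determined by the ordinal $s_\beta(j)<\mu_j$, so
$\prod_{p\in P_j}g(p)$ has cofinality at most $\mu_j$. The function $\pi$ maps both
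$P_j$ and $R_j$ onto $\fb_j$. Applying Lemma \ref{lem:repeat} twice, we get
\[ \cf\Bigl(\prod_{p\in R_j}g(p)\Bigr)=\cf\Bigl(\prod\fb_j\Bigr)
=\cf\Bigl(\prod_{p\in P_j}g(p)\Bigr)\leq\mu_j. \]
Take a cofinal subset of $\prod_{p\in R_j}g(p)$ of size at most $\mu_j$. For each
of its members $u$, put into $Z_j$ one $\alpha\in Z$ with
$u\leq F_\alpha\restriction R_j$.
\end{proof}

We can now reach a contradiction. The set $\bigcup_{j<\kappa}Z_j$ has size at most
$\mu$ and $Z$ is unbounded in $\mu^+$, so we may fix $\beta\in Z$ above all members
of $\bigcup_{j<\kappa}Z_j$. By Claim \ref{claim:witness}, for each $j<\kappa$ there
is $\beta_j\in Z\cap\beta$ such that
\begin{equation}\label{eq:above}
F_\beta(p)\leq F_{\beta_j}(p)\quad\text{for all }p\in R_j.
\end{equation}
Since $\beta_j<\beta$, we have $s_{\beta_j}(i)<s_\beta(i)$ for all sufficiently
large $i$. By the regularity of $\kappa$, there is an unbounded
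$Q_0\subseteq\kappa$ such that $s_{\beta_j}(i)<s_\beta(i)$ whenever $j<i$ are both
in $Q_0$. Apply the hypothesis on $\cT$ to $\la\beta_j\mid j\in Q_0\ra$. We obtain
$y\in\cT$ for which the set
\[ Q=\{j\in Q_0\mid\beta_j\in y\} \]
has size greater than $|\delta|=|\fa|$.

Let $i\in Q$. For every $j\in Q\cap i$, the ordinal $s_{\beta_j}(i)$ belongs to
$\bar y\cap s_\beta(i)$. So Claim \ref{claim:codes}, applied to $\xi=s_\beta(i)$
and $y$, gives a single $a_i\in\fa$ such that
\begin{equation}\label{eq:below}
F_{\beta_j}(i,a_i)<F_\beta(i,a_i)\quad\text{for all }j\in Q\cap i.
\end{equation}
If $i>\min(Q)$, then \eqref{eq:below} shows that two matrices with indices in $Z$
differ at $(i,a_i)$. By clause (1) of Lemma \ref{lem:delta}, it follows that
$(i,a_i)\in P$.

Thus $i\mapsto\pi(i,a_i)$ maps $Q\setminus\{\min(Q)\}$ into the smaller set $\fa$.
Choose $j<i$ in its domain with $\pi(j,a_j)=\pi(i,a_i)$. Then $\pi(i,a_i)\in\fb_j$,
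which means that $(i,a_i)\in R_j$. Now \eqref{eq:above} and \eqref{eq:below}
contradict each other at the point $(i,a_i)$, and Proposition \ref{prop:main} is
proved.

\section{Almost disjoint families}\label{adfamilies}

We now derive Theorem \ref{thm:density}. Note that if $\mathcal{A}$ is a family of
$\kappa$-sized subsets of a set of size $\mu$ whose pairwise intersections have
size less than $\kappa$, then $|\mathcal{A}|\leq\cD(\mu,\kappa)$. The reason is
that no member of a dense set is included in two members of $\mathcal{A}$. Applying
this to the graphs of the functions from Lemma \ref{lem:chain}, we see that
$\cD(\mu,\kappa)\geq\mu^+$.

\begin{lemma}\label{lem:below}
For every $\nu<\mu$, we have $\nu^\kappa\leq\cD(\mu,\kappa)$.
\end{lemma}

\begin{proof}
For each ordinal $\gamma\in[\mu,\mu^+)$, choose a dense subset of $[\gamma]^\kappa$
of size $\cD(\mu,\kappa)$. Let $\cT$ consist of the members of all these sets,
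together with the singletons of ordinals below $\mu^+$. Then
$|\cT|=\cD(\mu,\kappa)$.

Consider a sequence $\la\beta_j\mid j<\kappa\ra$ of ordinals below $\mu^+$. If its
range has size less than $\kappa$, then it takes some value $\kappa$ many times.
Otherwise its range is a bounded subset of $\mu^+$ of size $\kappa$, and so it
includes a member of $\cT$ of size $\kappa$. In both cases, some $y\in\cT$ contains
$\beta_j$ for $\kappa$ many $j$. Proposition \ref{prop:main} therefore applies to
every limit $\delta<\kappa$. Since $\kappa$ is uncountable, there is such a
$\delta$ with $\nu\leq\sigma^{+\delta}$.
\end{proof}

\begin{lemma}\label{lem:equal}
$\cD(\mu,\kappa)=\mu^\kappa$.
\end{lemma}

\begin{proof}
Clearly $\cD(\mu,\kappa)\leq\mu^\kappa$. If $\nu^\kappa\geq\mu$ for some $\nu<\mu$,
then $\mu^\kappa=\nu^\kappa\leq\cD(\mu,\kappa)$ by Lemma \ref{lem:below}.
Otherwise, since $\cf(\mu)=\kappa$, the tree ${}^{<\kappa}\mu$ has size $\mu$. It
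has $\mu^\kappa$ cofinal branches, and any two of them share fewer than $\kappa$
nodes. So again $\mu^\kappa\leq\cD(\mu,\kappa)$.
\end{proof}

It remains to produce the eventually different family. For each
$\varphi\colon\kappa\to\kappa$, fix a maximal eventually different family
$\cE_\varphi\subseteq\prod_{i<\kappa}\sigma^{+\varphi(i)}$. Let $x\in[\mu]^\kappa$
and let $e\colon\kappa\to x$ be a bijection. Then
$e\in\prod_{i<\kappa}\sigma^{+\varphi(i)}$ for some $\varphi$. By maximality, $e$
agrees with some $t\in\cE_\varphi$ on an unbounded set $b\subseteq\kappa$, and
$t[b]$ is a subset of $x$ of size $\kappa$. Hence the sets of size $\kappa$ which
have the form $t[b]$, with $t\in\bigcup_\varphi\cE_\varphi$ and $b\subseteq\kappa$,
are dense in $[\mu]^\kappa$. By Lemma \ref{lem:equal},
\[ \mu^\kappa\leq2^\kappa\cdot\sum_{\varphi\colon\kappa\to\kappa}|\cE_\varphi|. \]
The cardinal $\mu^\kappa$ is greater than $2^\kappa$, and it is regular by Lemma
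\ref{lem:power}. So $|\cE_\varphi|=\mu^\kappa$ for some $\varphi$, which
establishes Theorem \ref{thm:density}.

\begin{remark}
Proposition \ref{prop:main} also yields families with smaller intersections. For
example, suppose that $\aleph_\omega$ is a strong limit and
$2^{\aleph_\omega}>\aleph_{\omega_2+1}$. Let
$\mathcal{A}\subseteq[\aleph_{\omega_2}]^{\aleph_2}$ be a maximal family with
pairwise countable intersections. Take $\kappa=\omega_2$, $\sigma=2^{\aleph_2}$ and
$\delta=\omega$, and build $\cT$ as in Lemma \ref{lem:below}, with copies of
$\mathcal{A}$ in place of the dense sets. By maximality, the hypothesis of the
proposition holds. So $2^{\aleph_\omega}\leq|\mathcal{A}|+\aleph_{\omega_2+1}$, and
$\mathcal{A}$ has at least $2^{\aleph_\omega}$ members.
\end{remark}

\section{The Galvin--Hajnal rank}\label{ranks}

Theorem \ref{thm:rank} follows by combining Theorem \ref{thm:density} with the main
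lemma of Galvin and Hajnal \cite{GH}. That lemma is often stated under the
hypothesis which we are trying to avoid, so we repeat their argument in the form
that we need.

For unbounded $X\subseteq\kappa$ and $\psi,\varphi\colon\kappa\to\kappa$, write
$\psi<_X\varphi$ if $\psi(i)<\varphi(i)$ for all sufficiently large $i\in X$. Let
$\rk{\varphi}_X$ be the rank of $\varphi$ in this well founded relation. It depends
only on $\varphi\restriction X$, and $\rk{\varphi}_\kappa=\rk{\varphi}$. For
bounded $X$, we set $\rk{\varphi}_X=\infty$.

\begin{lemma}\label{lem:union}
$\rk{\varphi}_{X\cup Y}=\min(\rk{\varphi}_X,\rk{\varphi}_Y)$.
\end{lemma}

\begin{proof}
Shrinking the index set cannot decrease the rank, and this gives one inequality.
For the other, we may assume that $X$ and $Y$ are disjoint and unbounded. We show
by induction on $\eta$, for all $\varphi$, that if
$\rk{\varphi}_X,\rk{\varphi}_Y\geq\eta$, then $\rk{\varphi}_{X\cup Y}\geq\eta$.
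Given $\zeta<\eta$, choose $\psi_0<_X\varphi$ and $\psi_1<_Y\varphi$ with
$\rk{\psi_0}_X,\rk{\psi_1}_Y\geq\zeta$. Let $\psi$ agree with $\psi_0$ on $X$ and
with $\psi_1$ elsewhere. Then $\psi<_{X\cup Y}\varphi$, and
$\rk{\psi}_{X\cup Y}\geq\zeta$ by the induction hypothesis.
\end{proof}

\begin{lemma}[Galvin--Hajnal]\label{lem:gh}
Let $X\subseteq\kappa$ be unbounded, let $\varphi\colon\kappa\to\kappa$, and
suppose that $|A_i|\leq\sigma^{+\varphi(i)}$ for all $i\in X$. Then every
eventually different family $\cE\subseteq\prod_{i\in X}A_i$ has size at most
$\sigma^{+\rk{\varphi}_X}$.
\end{lemma}

\begin{proof}
We argue by induction on $\eta=\rk{\varphi}_X$, for all $X$ and $\varphi$ at once.
We may take $A_i=\sigma^{+\varphi(i)}$. Restriction to an unbounded subset of $X$
is one-to-one on $\cE$. So by Lemma \ref{lem:union}, we may shrink $X$ without
changing $\eta$ and assume that the values of $\varphi$ on $X$ are all zero, all
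limits, or all successors.

If they are zero, then $|\cE|\leq\sigma^\kappa=\sigma$.

If they are limits, then each member of $\cE$ lies in
$\prod_{i\in X}\sigma^{+\psi(i)}$ for some $\psi<_X\varphi$. There are at most
$2^\kappa\leq\sigma$ such functions $\psi$, and by induction each of them accounts
for at most $\sigma^{+\eta}$ members of $\cE$.

Finally, suppose that $\varphi(i)=\psi(i)+1$ for all $i\in X$, and let
$\zeta=\rk{\psi}_X<\eta$. For $t,t'\in\cE$, let
$Y(t',t)=\{i\in X\mid t'(i)\leq t(i)\}$, and define
\[ N(t)=\{t'\in\cE\mid\rk{\psi}_{Y(t',t)}=\zeta\}. \]
We have $|t(i)+1|\leq\sigma^{+\psi(i)}$ for $i\in X$. So by induction, for each
fixed $Y$ there are at most $\sigma^{+\zeta}$ many $t'\in N(t)$ with $Y(t',t)=Y$.
Hence $|N(t)|\leq\sigma^{+\zeta}$. Since $X=Y(t',t)\cup Y(t,t')$, Lemma
\ref{lem:union} shows that for all $t,t'\in\cE$, either $t'\in N(t)$ or
$t\in N(t')$.

If $|\cE|>\sigma^{+(\zeta+1)}$, choose $\cE'\subseteq\cE$ of size
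$\sigma^{+(\zeta+1)}$ and then $t\in\cE\setminus\bigcup_{t'\in\cE'}N(t')$. We get
$\cE'\subseteq N(t)$, which is impossible. So
$|\cE|\leq\sigma^{+(\zeta+1)}\leq\sigma^{+\eta}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rank}]
Take $\varphi$ from Theorem \ref{thm:density}. By Lemma \ref{lem:gh},
$\mu^\kappa\leq\sigma^{+\rk{\varphi}}$.

For (1), let $\kappa=\omega_1$ and $\sigma=2^{\aleph_1}=\aleph_\gamma$, where
$\gamma<\omega_1$. Then $\mu=\aleph_{\omega_1}$, so
$\aleph_{\omega_1}^{\aleph_1}\leq\aleph_{\gamma+\rk{\varphi}}$. This inequality
forces $\rk{\varphi}$ to be uncountable, and so $\gamma+\rk{\varphi}=\rk{\varphi}$.
For (2), note that if $\aleph_\omega$ is a strong limit, then (1) applies and
$2^{\aleph_\omega}=\aleph_\omega^{\aleph_0}\leq\aleph_{\omega_1}^{\aleph_1}$.
\end{proof}

\section{Chang's Conjecture}\label{chang}

To obtain Theorem \ref{thm:chang}, we only have to bound the ranks. The arguments
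for this are well known (compare \cite{MagidorCC,JP,DK}), and we include them for
completeness.

Let $\kappa$ be regular and uncountable. For $0<\eta<\kappa^+$, fix a surjection
$e_\eta\colon\kappa\to\eta$, and let $e_0$ be the empty function. The $\eta$-th
\emph{canonical function} $c_\eta\colon\kappa\to\kappa$ is given by
$c_\eta(i)=\otp(e_\eta[i])$.

\begin{definition}\label{def:wcc}
The \emph{weak Chang conjecture} holds at $\kappa$ if there is no
$\varphi\colon\kappa\to\kappa$ such that for every $\eta<\kappa^+$, the set
$\{i<\kappa\mid c_\eta(i)\leq\varphi(i)\}$ contains a club.
\end{definition}

By a $\kappa^+$-saturated ideal on $\kappa$, we mean a proper $\kappa$-complete
ideal $I$ which contains all singletons and for which $\mathcal{P}(\kappa)/I$ has
the $\kappa^+$-chain condition.

\begin{lemma}\label{lem:small}
Each of the following implies that $\rk{\varphi}<\kappa^+$ for every
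$\varphi\colon\kappa\to\kappa$.
\begin{enumerate}
\item The weak Chang conjecture holds at $\kappa$.
\item $\kappa=\rho^+$ and $(\kappa^+,\kappa)\twoheadrightarrow(\kappa,\rho)$.
\item $\kappa=\rho^+$ and $\kappa$ carries a $\kappa^+$-saturated ideal.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), it is enough to show by induction on $\eta<\kappa^+$ that if
$\rk{\varphi}\geq\eta$, then $c_\eta\leq\varphi$ on a club. For each $\zeta<\eta$,
there is $\psi<^*\varphi$ with $\rk{\psi}\geq\zeta$, so by induction
$c_\zeta<\varphi$ on a club $C_\zeta$. For club many $i<\kappa$, every
$\zeta\in e_\eta[i]$ satisfies $i\in C_\zeta$ and $e_\zeta[i]=\zeta\cap e_\eta[i]$.
For such $i$, the ordinals $c_\zeta(i)$ with $\zeta\in e_\eta[i]$ are exactly the
ordinals below $c_\eta(i)$, and all of them are less than $\varphi(i)$. Hence
$c_\eta(i)\leq\varphi(i)$.

Next we show that (2) implies (1). Suppose that for each $\eta<\kappa^+$ we have
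$c_\eta\leq\varphi$ on a club $C_\eta$. Let $\chi$ be a large regular cardinal and
equip $H(\chi)$ with a well ordering. By (2), there is $N_0\prec H(\chi)$ which
contains $\varphi$ and $\la(e_\eta,C_\eta)\mid\eta<\kappa^+\ra$, with
$|N_0\cap\kappa^+|=\kappa$ and $|N_0\cap\kappa|\leq\rho$. Let $N$ be the Skolem
hull of $N_0\cup\rho$. Every member of $N\cap\kappa$ is in the range of some
function from $\rho^{<\omega}$ to $\kappa$ which belongs to $N_0$. So
$\sup(N\cap\kappa)=\sup(N_0\cap\kappa)<\kappa$, and since $\rho\subseteq N$, the
set $N\cap\kappa$ is an ordinal $i<\kappa$. For every $\eta\in N\cap\kappa^+$, we
have $i\in C_\eta$ and $e_\eta[i]=N\cap\eta$, so
$\otp(N\cap\eta)\leq\varphi(i)<\kappa$. This contradicts
$|N\cap\kappa^+|=\kappa$.

For (3), let $I$ be such an ideal and let $G$ be generic for
$\mathcal{P}(\kappa)/I$. The generic ultrapower is well founded
\cite[Chapter 22]{Jech}, so it gives an embedding $j\colon V\to M\subseteq V[G]$
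with $M$ transitive and critical point $\kappa$. By the chain condition,
$(\kappa^+)^V$ is a cardinal in $V[G]$, and so
$j(\kappa)=(\rho^+)^M\leq(\kappa^+)^V$. If $\psi<^*\varphi$, then
$[\psi]_G<[\varphi]_G$. It follows by induction on the rank that
$\rk{\varphi}^V\leq[\varphi]_G<j(\kappa)$.
\end{proof}

Theorem \ref{thm:chang} is the case $\delta=\omega$ and $\kappa=\omega_1$ of the
following.

\begin{theorem}\label{thm:general}
Let $\aleph_\delta$ be a singular strong limit cardinal, and let $\kappa$ be a
regular cardinal with $\delta<\kappa<\aleph_\delta$. If $\kappa$ satisfies one of
the hypotheses of Lemma \ref{lem:small}, then
$2^{\aleph_\delta}<\aleph_{\kappa^+}$.
\end{theorem}

\begin{proof}
Let $\sigma=2^\kappa=\aleph_\gamma$. Then $\gamma<\delta<\kappa$, so
$\sigma^{+\kappa}=\aleph_\kappa$. By Theorem \ref{thm:rank} and Lemma
\ref{lem:small}, there is $\varphi\colon\kappa\to\kappa$ such that
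\[ 2^{\aleph_\delta}=\aleph_\delta^{\cf(\delta)}\leq\aleph_\kappa^{\kappa}
\leq\aleph_{\gamma+\rk{\varphi}}<\aleph_{\kappa^+}. \qedhere \]
\end{proof}

\begin{remark}
For $\delta<\aleph_\delta$, taking $\kappa=|\delta|^+$ shows that the weak Chang
conjecture at $|\delta|^+$ replaces Shelah's bound $\aleph_{|\delta|^{+4}}$ by
$\aleph_{|\delta|^{++}}$. For instance,
$(\aleph_3,\aleph_2)\twoheadrightarrow(\aleph_2,\aleph_1)$ implies that
$2^{\aleph_\delta}<\aleph_{\omega_3}$ for every strong limit $\aleph_\delta$ with
$\omega\leq\delta<\omega_2$.
\end{remark}

\end{document}
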